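\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\dv}{\textnormal{div}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Cone singularities at smooth fibres]{Cone singularities of the collapsing K\"ahler-Ricci flow at smooth fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the K\"ahler-Ricci flow collapses a Fano fibration in finite time, its limit is expected to be a K\"ahler metric on the base away from the singular fibres. We show that this is false. We exhibit holomorphic submersions onto $\CP^1$, all of whose fibres are Fano manifolds, on which the flow converges to a current with a cone point. The cone angle is computed exactly and is a transcendental multiple of $2\pi$. The limit is therefore not even bounded, and the Type I blow-ups along the corresponding smooth fibre split off no Euclidean factor.
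\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

The analytic minimal model program of Song and Tian \cite{ST} seeks to carry out the contractions of birational geometry by the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega(t)}{\partial t}=-\ric(\omega(t)),\qquad \omega(0)=\omega_0 .
\end{equation}
This paper concerns the collapsing case. Let $X$ be a projective manifold of dimension $n$ on which (\ref{krf}) has maximal time $T<\infty$. Suppose that the limiting class is the pullback of a K\"ahler class under a Fano fibration
$$\Phi:X\to Y,\qquad 0<\dim Y<n,$$
and let $Y^\circ$ be the set of regular values of $\Phi$. The expected picture has three parts.

\begin{enumerate}
\item The scalar curvature and the fibre diameters satisfy Type I bounds. The flow converges to a current $\omega_T$ on $Y$, and to a metric space $(Y,d_T)$.

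\medskip

\item Over $Y^\circ$, the limit $\omega_T$ is a K\"ahler metric (see \cite[Section 4]{Tos} and \cite[Section 1]{Bed}). In the weakest form of this conjecture, $\omega_T$ has locally bounded coefficients on $Y^\circ$.

\medskip

\item Correspondingly, Type I blow-ups at points over $Y^\circ$ should split off the flat tangent space of the base.
\end{enumerate}

The bounds in (1) were conjectured by Jian, Song and Tian \cite{JST}, who proved the scalar curvature bound near their Ricci vertices. Part (1) is now a theorem of Jian and Song \cite{JS3,JS4}.

Parts (2) and (3) have mainly been studied for Fano bundles. There the horizontal estimates of Song-Sz\'ekelyhidi-Weinkove \cite{SSW} and Fu-Zhang \cite{FZ} show that $\omega_T$ is bounded. The splitting (3) was conjectured for bundles in \cite{JST} and proved by Jian and Song \cite{JS1}; see also \cite{JS2}. On surfaces, collapsing singularities are completely described in \cite{CCHZ,XZ}, and splitting fails only at singular fibres.

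We show that (2), even in its weakest form, and (3) both fail in general. The flow can create a singularity on the base of a fibration which has no singular fibre at all.

\subsection{The limiting current}

Let $y$ be the affine coordinate on $\CP^1$. For a positive current $\omega_T$ on $\CP^1$, put
$$A(r)=\int_{\{|y|<r\}}\omega_T .$$

\begin{theorem}\label{main1}
For every integer $k\geq 90$ there exist a projective manifold $X$ with an action of $K=SO(2k+1)\times S^1$, a holomorphic submersion $\Phi:X\to\CP^1$ whose fibres are all Fano manifolds, and a transcendental number $\beta\in(0,1)$ with the following property. Let $\omega_0$ be any $K$-invariant K\"ahler metric whose limiting class is the pullback of a K\"ahler class on $\CP^1$. Then $\omega_T$ is rotationally symmetric, and
\begin{equation}\label{cone}
\lim_{r\to0}\frac{A(ar)}{A(r)}=a^{2\beta}\qquad\text{for all }a>0 .
\end{equation}
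Equivalently, the dilations of $\omega_T$ at $0$, divided by $A(r)$, converge weakly to a multiple of the flat cone metric $\ddbar|y|^{2\beta}$ of angle $2\pi\beta$.
\end{theorem}

Such initial metrics exist in every class $2\pi c_1(X)+\kappa\,\Phi^*[\omega_{\rm FS}]$ with $\kappa$ large. The number $\beta$ is the unique positive solution of
\begin{equation}\label{beta}
\int_0^{k+1}(z+\beta-3)\,w(z)\,e^{-z/\beta}\,dz=0,
\end{equation}
where
\begin{equation}\label{w}
w(z)=z(z+1)(z+2)\big((k+2)^2-(z+1)^2\big)^{k-2}.
\end{equation}
As $k\to\infty$, the number $1/\beta$ tends to the real root of $h^3+2h^2-h-5$, so that $\beta\to0.727\ldots$

The fibres $X_y=\Phi^{-1}(y)$ with $y\neq0$ are flag manifolds of $SO(2k+2)$, and $X_0$ is a smooth K-unstable degeneration of them. The heuristic is as follows. The Fano K\"ahler-Ricci flow of $X_0$ drifts along a holomorphic vector field, and the drift amplifies the deformation from $X_0$ to $X_y$. If this amplification outruns the parabolic rescaling, the base metric has to stretch in order to keep $X_0$ apart from its neighbours. The difficulty is to find a \emph{smooth} Fano manifold for which the drift is fast enough.

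Smooth Fano degenerations of homogeneous spaces were found by Pasquier-Perrin \cite{PP} and Weber-Wi\'sniewski \cite{WW}; see also \cite{QL,PV}. For $k=2$ our construction gives the degeneration of \cite{WW}, and we claim no novelty for the family itself.

\subsection{The estimate for the Ricci potential}

Take $T=1$, and set $s=-\log(1-t)$ and $\tilde\omega(s)=e^s\omega(t)$. On $X_\C=\Phi^{-1}(\C)$ there is a Ricci potential $v$, defined in Section \ref{basic}, with
\begin{equation}\label{ricpot}
\ric(\tilde\omega)+\ddbar v=\tilde\omega .
\end{equation}
Let $f\geq0$ be the Hamiltonian of the circle action with respect to $\tilde\omega$, normalized as in Section \ref{basic}. Theorem \ref{main1} rests on the following estimate.

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1}, put $\delta=v-\beta^{-1}(f-3)$. Then for every $N>0$ and all large $s_0$,
$$\int_{s_0}^\infty\int_{\{f\leq N\}}\min(\delta^2,|\delta|)\;\tilde\omega(s)^n\,ds<\infty .$$
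\end{theorem}

The proof is a noncompact version of the monotonicity of the modified Ding functional, carried out on the moment polygon. It borrows several ideas from the compact Fano case: the entropy inequalities of \cite{TZZZ,He,DS}, the convex analysis of \cite{BB}, Delcroix's barycenter condition \cite{Del}, and the Chebyshev transform \cite{WN}. Limits of the flow on compact spherical Fano manifolds were determined in \cite{LTZ,LL,WZ}. Equation (\ref{beta}) is the critical point equation for the weighted volume of \cite{SZ} along one ray of valuations.

Theorem \ref{main1} is a counterexample in high dimension, for invariant initial metrics. It does not exclude that $\omega_T$ is always smooth on some Zariski open set smaller than $Y^\circ$; see Section \ref{further}.

\section{Applications}\label{app}

In this section, $\omega(t)$ is any of the flows in Theorem \ref{main1}.

\subsection{Horizontal estimates and the limiting distance}

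\begin{corollary}\label{cor1}
The following hold.
\begin{enumerate}
\item We have $A(r)=r^{2\beta+o(1)}$. On no neighbourhood of $0$ does $\omega_T$ have a density in $L^q$ with $q>(1-\beta)^{-1}$, and $\omega_T$ is not an orbifold metric there.

\smallskip

\item The restriction of $\omega(t)$ to any holomorphic section of $\Phi$ over a neighbourhood of $0$ is unbounded as $t\to T$.

\smallskip

\item There is $C>0$ such that $C^{-1}A(|y|)\leq d_T(0,y)^2\leq CA(|y|)$ for small $y$. In particular $d_T(0,y)=|y|^{\beta+o(1)}$.
\end{enumerate}
\end{corollary}

Thus local triviality cannot be weakened to smoothness in the horizontal estimate of \cite{FZ}.

\subsection{Type I blow-up limits}

The same is true of the splitting theorem of \cite{JS1}.

\begin{theorem}\label{nosplit}
Let $x\in X_0$ and $t_i\to T$. No pointed Gromov-Hausdorff limit of $(X,(T-t_i)^{-1}\omega(t_i),x)$ splits off a line isometrically.
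\end{theorem}

\medskip

Section \ref{back} states the results that we quote. Section \ref{fib} constructs the fibration, and Section \ref{basic} transfers the flow to the moment polygon. Theorem \ref{main2} is proved in Section \ref{ding}, Theorem \ref{main1} in Section \ref{angle}, and the applications in Section \ref{dist}. Section \ref{further} lists two questions.

\section{Background on finite time singularities and moment polytopes}\label{back}

\subsection{Notations and conventions}

For a volume form $\Omega$ and a holomorphic vector field $\xi$, we write $\ric(\Omega)=-\ddbar\log\Omega$ and $\dv_\Omega\,\xi=(L_\xi\Omega)/\Omega$. If $\sigma$ is a section of $K_X^{-1}$, then $|\sigma|^2\Omega$ is a function and $|\sigma|^{-2}$ is a singular volume form. We use $\Delta=\textnormal{tr}_\omega\ddbar$ and $R=\textnormal{tr}_\omega\ric(\omega)$. Constants $C$ and $c$ are independent of time.

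\subsection{Preliminary results}

\begin{theorem}[Jian-Song]\label{js}
Let $\omega(t)$ solve (\ref{krf}) on a compact K\"ahler manifold, with $T<\infty$ and limiting contraction $\Phi:X\to Y$.
\begin{enumerate}
\item \cite[Theorem 1.1]{JS3} We have $|R|\leq C/(T-t)$.
\item \cite[Theorem 1.2 and the paragraph after it]{JS4} The distance functions of $\omega(t)$ converge uniformly to $\Phi^*d_T$, where $d_T$ is a distance inducing the topology of $Y$.
\item \cite[Theorem 1.3]{JS4} For $x\in X$ and $t_i\to T$, the spaces $(X,(T-t_i)^{-1}\omega(t_i),x)$ subconverge in the pointed Gromov-Hausdorff sense to a normal variety $\cZ$, which is the metric completion of its regular part $\cR$. The rescaled flows converge smoothly on a space-time neighbourhood of each point of $\cR$.
\end{enumerate}
\end{theorem}

Only part (1) enters the proofs of Theorems \ref{main1} and \ref{main2}.

Next let a compact connected group $K$ act on a compact connected symplectic manifold $X$ of real dimension $2n$, with moment map $\mu$. Let $\mu_+(x)$ be the point of the closed positive Weyl chamber which is conjugate to $\mu(x)$. The following lemma collects the convexity and principal cross-section theorems \cite{Kir,LMTW} and the Duistermaat-Heckman theorem \cite{DH}.

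\begin{lemma}\label{ham}
The set $\mu_+(X)$ is a convex polytope, and its relative interior lies in one open face of the chamber. Let $d$ be its dimension, and let $\Sigma$ be the set of positive roots which do not vanish on it. Then $d+|\Sigma|\leq n$. If equality holds, then:
\begin{enumerate}
\item the preimage of each relatively interior point is a single $K$-orbit, of real codimension $d$;
\item $\mu_+$ pushes the Liouville measure to a constant times $\prod_{\alpha\in\Sigma}\langle\alpha,\cdot\rangle$ times Lebesgue measure on the polytope.
\end{enumerate}
\end{lemma}

Indeed, the principal cross-section is a symplectic manifold of dimension $2(n-|\Sigma|)$ with an effective Hamiltonian action of a $d$-torus, whose moment map has connected fibres. In the case of equality it is toric. The product in (2) is, up to a constant, the volume of the coadjoint orbit.

\section{A smooth Fano fibration}\label{fib}

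\subsection{The construction}

Let $V=\C^{2k+1}$, with its standard quadratic form $q$. Let $Z$ be the variety of isotropic $k$-planes $S\subset V$. We also write $S$ for the tautological bundle, and put $\cM=\det S^*$. Since $T_Z$ is an extension of $\Lambda^2S^*$ by $S^*$, we have $K_Z^{-1}=\cM^k$. The form $q$ is nondegenerate on the line bundle $S^\perp/S$, and $Z$ is simply connected. So there is an $SO(V)$-invariant surjection $\ell:S^\perp\to\mathcal O_Z$ with kernel $S$ and $\ell^2=q$.

Regard a point of $\CP^1$ as a line of vectors $(u_0,u_1)\in\C^2$, with $y=u_1/u_0$. Over $Z\times\CP^1$ consider the vector bundle of rank $k+1$
$$\cE=\{(e,u_0,u_1)\in S^\perp\oplus\mathcal O_{\CP^1}(-1)\ :\ \ell(e)=u_1\}.$$
We define
$$X={\rm Gr}(k-1,\cE),$$
the bundle of $(k-1)$-planes $U\subset\cE$. The projection $\Phi:X\to\CP^1$ is a submersion, and $n=\dim X=(k^2+5k-2)/2$. The group $SO(V)$ acts on every fibre of $\Phi$. It commutes with the $\C^*$-action
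$$\varrho\cdot(e,u_0,u_1)=(\varrho e,u_0,\varrho u_1).$$
We denote the generator of this action by $\zeta$, so that $\zeta y=y$. The group $K$ is the standard maximal compact subgroup of $SO(V)\times\C^*$.

\begin{lemma}
Every fibre of $\Phi$ is a Fano manifold.
\end{lemma}

\begin{proof}
Put $\cL=\det U^*$. Over $\C$ the map $u_0:\cE\to\mathcal O$ is onto with kernel $S$, so $\det\cE=\cM^{-1}$. Hence $\det{\rm Hom}(U,\cE/U)=\cL^{k+1}\otimes\cM^{1-k}$, and
\begin{equation}\label{anti}
K_{X_\C}^{-1}=\cL^{k+1}\otimes\cM\otimes\Phi^*T_\C .
\end{equation}
For $y\in\C$, the map $(e,u_0)$ embeds $\cE$ in $V\oplus\C$. This embeds $X_y$ in ${\rm Gr}(k-1,V\oplus\C)\times Z$, where $\cL^{k+1}\otimes\cM$ is ample. For $y\neq0$, including $y=\infty$, the map $e$ identifies $\cE$ with $S^\perp$. Thus $X_\infty\cong X_1$.
\end{proof}

\subsection{Anticanonical sections}

Over $X_\C$, the Pl\"ucker vector of $U$ lies in $\Lambda^{k-1}(V\oplus\C)=\Lambda^{k-1}V\oplus\Lambda^{k-2}V$. Its two components $\mathbf a,\mathbf b$ are vector valued sections of $\cL$. The Pl\"ucker vector $\mathbf m$ of $S$ is a $\Lambda^kV$-valued section of $\cM$. These three representations of $SO(V)$ are irreducible, and $\Lambda^jV$ has highest weight $\varepsilon_1+\dots+\varepsilon_j$.

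Fix a Borel subalgebra of $\mathfrak{so}(V)$. Let $a,b,m$ be the scalar sections obtained from $\mathbf a,\mathbf b,\mathbf m$ by applying highest weight functionals of norm one. By irreducibility, none of them vanishes identically on a fibre. For $\lambda=(z,p)\in[0,k+1]\times\R$, use (\ref{anti}) to define
\begin{align*}
|\sigma_\lambda|^2&=|a|^{2z}\,|b|^{2(k+1-z)}\,|m|^2\,|y|^{2p}\,|\partial_y|^2,\\
\|\sigma_\lambda\|^2&=|\mathbf a|^{2z}\,|\mathbf b|^{2(k+1-z)}\,|\mathbf m|^2\,|y|^{2p}\,|\partial_y|^2 .
\end{align*}
Here $\sigma_\lambda$ is a multivalued section of $K_X^{-1}$. We write $\eta=\log|y|^2$ throughout.

\begin{lemma}\label{sections}
The following hold.
\begin{enumerate}
\item Under Lie derivatives, $\sigma_\lambda$ is an eigensection of the Borel subalgebra with weight $\pm(k+2,\dots,k+2,z+1,1)$. Moreover $L_\zeta\sigma_\lambda=(z+p-3)\sigma_\lambda$.
\item For every $K$-invariant volume form $\nu$ on $X_\C$,
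$$\sup\|\sigma_\lambda\|^2\nu\leq C(k)\sup|\sigma_\lambda|^2\nu .$$
\item If $z>2$, then $\eta$ pushes the measure $\|\sigma_\lambda\|^{-2}$ to $c_z\,e^{(3-z-p)\eta}d\eta$, where $c_z<\infty$ is independent of $p$.
\end{enumerate}
\end{lemma}

The sign in (1) is a matter of convention. It plays no role, since $-1$ belongs to the Weyl group.

\begin{proof}
(1) The first assertion follows by adding the three highest weights. For the second, note that $\zeta(a/b)=a/b$ and $\zeta y=y$. So it suffices to find the weight of the eigensection $b^{k+1}m\,\partial_y$.

Over $y=0$ we have $\cE=S\oplus\C$. The points $U=U'\oplus\C$ with $U'\subset S$ are fixed by $\zeta$, and $bm\neq0$ at a general one. The nonzero tangent weights there all equal $1$. They occur on $T_0\CP^1$ and on the plane ${\rm Hom}(\C,S/U')$. Their sum is $3$, so the weight of the section is $-3$.

(2) Take unit vectors in the three representations, move them by $g\in SO(2k+1)$, and apply the highest weight functionals. This gives three real analytic functions of $g$, none identically zero, and each of modulus at most one. The maximum modulus of their product is positive, and by compactness it has a lower bound independent of the vectors. So each $K$-orbit contains a point where $|a|\geq c|\mathbf a|$, $|b|\geq c|\mathbf b|$ and $|m|\geq c|\mathbf m|$. The claim follows because $\|\sigma_\lambda\|^2\nu$ is $K$-invariant.

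(3) We may assume $z+p=3$. Then the measure is $\C^*$-invariant by (1). On $\Phi^{-1}(\C^*)\cong X_1\times\C^*$ it is the product of Haar measure and a measure on $X_1$, which we must show is finite.

On $X_1$, neither $\mathbf a$ nor $\mathbf m$ vanishes. The norm of $\mathbf b$ is comparable to that of the section $u_0|_U$ of $U^*$. This section vanishes transversally, in complex codimension $k-1$, because $u_0:\cE\to\mathcal O$ is onto. Hence $|\mathbf b|^{-2(k+1-z)}$ is integrable exactly when $k+1-z<k-1$.
\end{proof}

\subsection{The cone angle}

Let $P=(0,k+1)\times(0,\infty)$. For $h>0$, let $\gamma_h$ be the probability measure on $P$ proportional to
$$e^{-h(z+p)}w(z)\,dz\,dp,$$
with $w$ as in (\ref{w}). The mean of $z+p$ decreases strictly from $\infty$ to $0$ as $h$ increases, since its derivative is minus the variance. From now on, \emph{$h$ is the value for which this mean is $3$}, and
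$$\gamma=\gamma_h,\qquad \beta=1/h .$$
The mean of $p$ is $\beta$. So $\beta$ solves (\ref{beta}), and the barycenter of $\gamma$ is
$$\bar\lambda=(3-\beta,\beta).$$

\begin{lemma}\label{number}
The number $\beta$ is transcendental. If $k\geq90$, then $\beta<1$.
\end{lemma}

\begin{proof}
Let $I_x$ be the integral of the integrand of (\ref{beta}) over $(x,\infty)$. Then $I_0=I_{k+1}$. This number is nonzero, because the integrand has one sign on $(k+1,\infty)$. If $\beta$ were algebraic, then $I_0$ and $e^{(k+1)/\beta}I_{k+1}$ would be algebraic. Then $e^{(k+1)/\beta}$ would be algebraic, contradicting the Hermite-Lindemann theorem.

The inequality $\beta<1$ says that the mean of $z$ for $\gamma_1$ exceeds $2$. Put $w_0=z(z+1)(z+2)$ and $x=(z-2)(z+4)\geq-8$. On $(0,k+1)$, the function $w$ is a positive multiple of $w_0\rho$, where
$$\rho=\Big(1-\frac{x}{(k+2)^2-9}\Big)_+^{k-2}.$$
For $z\geq2$, Bernoulli's inequality gives $\rho\geq1-x/k$. For $0\leq z\leq2$ we have $\rho\leq e^{-x/k}\leq1-2x/k$. In both cases
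$$(z-2)\rho\geq(z-2)-\tfrac2k(z-2)^2(z+4).$$
Now
\begin{align*}
(z-2)w_0&=z^4+z^3-4z^2-4z,\\
(z-2)^2(z+4)w_0&=z^6+3z^5-10z^4-20z^3+24z^2+32z .
\end{align*}
Their integrals against $e^{-z}dz$ on $(0,\infty)$ are $18$ and $800$. Therefore
$$\int_0^\infty(z-2)\,w_0\,\rho\,e^{-z}dz\geq18-\frac{1600}{k}>0 .\qedhere$$
\end{proof}

We assume $k\geq90$ from now on. The first coordinate of $\bar\lambda$ then exceeds $2$, so Lemma \ref{sections}(3) applies at $\bar\lambda$.

\section{The complex Monge-Amp\`ere flow and basic estimates}\label{basic}

\subsection{The Ricci potential}

Rescale so that $T=1$, and write $\tau=1-t=e^{-s}$. Put $\theta=\kappa\log(1+|y|^2)$, where $\kappa>0$ is chosen so that $\omega_Y=\ddbar\theta$ represents the limiting class. Choose a $K$-invariant volume form $\Omega$ on $X$ with $\ric(\Omega)=\omega_0-\omega_Y$. Then
$$\omega(t)=\tau\,\ric(\Omega)+\omega_Y+\ddbar\varphi,\qquad \dot\varphi=\log\frac{\omega(t)^n}{\Omega},\qquad\varphi(0)=0,$$
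and $\varphi$ is $K$-invariant. On $X_\C$ define
$$\nu_s=\exp\big(c(s)-e^s(\theta+\varphi)\big)\,\Omega,$$
where $c(s)$ makes $\nu_s$ a probability measure. Then $\ric(\nu_s)=\tilde\omega(s)$. We set
$$v=-\partial_s\log\nu_s=\dot\varphi+e^s(\theta+\varphi)-c'(s).$$
It follows that
\begin{equation}\label{nu}
\nu_s={\rm const}\cdot e^{-v}\,\tilde\omega^n,\qquad \int v\,d\nu_s=0,
\end{equation}
and hence (\ref{ricpot}) holds.

\begin{lemma}\label{limit}
The function $\varphi$ is bounded, and $\theta+\varphi$ converges uniformly on $X_\C$ as $t\to1$. The limit has the form $\Psi(\eta)$, with $\Psi$ convex. Its left derivative satisfies $\Psi'>0$, $\Psi'(-\infty)=0$ and $A(r)=2\pi\Psi'(\log r^2)$. Moreover,
\begin{equation}\label{typeI}
\big|v+c'(s)-e^s\Psi(\eta)\big|\leq C .
\end{equation}
\end{lemma}

\begin{proof}
We have $\ddot\varphi=-R$. By Theorem \ref{js}(1), $|\dot\varphi|\leq C(1+s)$, so $\varphi$ converges uniformly to a continuous function $\varphi_1$. Taylor's formula gives
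$$|\varphi_1-\varphi-\tau\dot\varphi|\leq\int_t^1(1-t')\,|R|\,dt'\leq C\tau .$$
The function $\theta+\varphi_1$ is plurisubharmonic on $X_\C$, and hence constant on fibres. It therefore comes from a continuous, rotationally symmetric, subharmonic function on $\C$, which is a potential of $\omega_T$. This proves everything except $\Psi'>0$. That inequality follows from the parabolic Schwarz lemma $\omega(t)\geq c\,\omega_Y$ (see \cite[Lemma 4.1]{JST}).
\end{proof}

\subsection{The moment polygon}

For $\xi\in\mathfrak{so}(V)\oplus\C\zeta$, put $\mu_\xi=-\dv_{\nu_s}\xi$. Since $\ric(\nu_s)=\tilde\omega$, we have $\iota_\xi\tilde\omega=\sqrt{-1}\,\overline\partial\mu_\xi$. As $\nu_s$ is $K$-invariant, $\mu$ is a moment map for $K$. It extends smoothly to $X$, because $\xi\theta$ does. We define
$$f=\mu_\zeta+3 .$$
For large $s$, the form $\nu_s$ vanishes to high order along $X_\infty$. Stokes' theorem then gives
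\begin{equation}\label{bary}
\int(f-3)\,d\nu_s=0 .
\end{equation}

The sections $\sigma_{(0,0)}$ and $\sigma_{(k+1,0)}$ are rational on $X$ and regular on $X_\C$. Also $|c(s)|\leq Ce^s$. So there is $N_0$ such that, for $p\geq0$,
\begin{equation}\label{growth}
\log\big(|\sigma_\lambda|^2\nu_s\big)\leq(N_0+p-\kappa e^s)\log(1+|y|^2)+Ce^s .
\end{equation}
From now on $s$ is large. Put $Q_s=P\cap\{p<\kappa e^s-N_0-1\}$. For $\lambda\in Q_s$, the maximum
$$\psi(\lambda,s)=\max_{X_\C}\ \log\big(|\sigma_\lambda|^2\nu_s\big)$$
exists by (\ref{growth}). We identify $\lambda=(z,p)$ with the point
$$\big((k+2,\dots,k+2,z+1,1),\ z+p-3\big)$$
of the Weyl chamber of $K$.

\begin{lemma}\label{polygon}
The moment polytope $\Pi_s$ of $\tilde\omega(s)$ satisfies $Q_s\subset\Pi_s\subset\overline P$. Each interior point of $\Pi_s$ corresponds to one $K$-orbit. For $\lambda\in Q_s$, this orbit contains all maximum points of $|\sigma_\lambda|^2\nu_s$. The measure $\tilde\omega^n$ is pushed to $C_s\,w(z)\,dz\,dp$ on $\Pi_s$, where $0<C_s\leq C$.
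\end{lemma}

\begin{proof}
Let $x$ be a maximum point. Let $\xi$ be $\zeta$ or an element of the Borel subalgebra, and write $L_\xi\sigma_\lambda=\chi(\xi)\sigma_\lambda$. At $x$,
$$0=\xi\log\big(|\sigma_\lambda|^2\nu_s\big)=\chi(\xi)-\mu_\xi .$$
Thus $\mu(x)$ vanishes on the positive root spaces, and by reality on the negative ones. By Lemma \ref{sections}(1), $\mu_+(x)=\lambda$. Hence $Q_s\subset\Pi_s$.

The positive roots of $SO(2k+1)$ are $\varepsilon_i$ and $\varepsilon_i\pm\varepsilon_j$ with $i<j$. Exactly $k^2-\binom{k-2}{2}=n-2$ of them are nonzero on $Q_s$. So equality holds in Lemma \ref{ham}, with $d=2$, and $\Pi_s$ lies in the $(z,p)$-plane. The roots which are not constant on this plane are $\varepsilon_{k-1}$, $\varepsilon_{k-1}\pm\varepsilon_k$, and $\varepsilon_i\pm\varepsilon_{k-1}$ for $i\leq k-2$. Their product is $w(z)$. We have $C_s\leq C$, because $\int_X\tilde\omega^n\leq Ce^s$ and $\int_{Q_s}w\geq ce^s$.

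The walls of the chamber give $0\leq z\leq k+1$ on $\Pi_s$. It remains to show that $p\geq0$. All our vector fields are tangent to $X_0$. Maximizing $|\sigma_{(z,0)}|^2\nu_s$ over $X_0$ therefore shows that $\mu_+(X_0)$ contains the segment $(0,k+1)\times\{0\}$. So the connected manifold $X_0$ is not a single orbit, and it contains no orbit of real codimension two in $X$. Hence the segment lies in the boundary of the convex set $\Pi_s$.
\end{proof}

We now regard $K$-invariant functions as functions of $(\lambda,s)$. For example,
$$f=z+p,\qquad \delta=v-h(z+p-3).$$

\begin{lemma}\label{legendre}
On $Q_s$ the function $\psi(\cdot,s)$ is convex, and
$$|\psi|\leq Ce^s,\qquad \partial_s\psi=-v,\qquad\partial_p\psi=\eta .$$
Also, $v$ is bounded on $Q_s$, locally uniformly in $s$.
\end{lemma}

\begin{proof}
The function $\psi$ is a supremum of affine functions of $\lambda$. The upper bound follows from (\ref{growth}), and the lower bound by evaluating at a fixed general point of $X_1$. These two bounds confine the maximum points to a compact subset of $X_\C$, which gives the last assertion.

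The derivatives of $\log(|\sigma_\lambda|^2\nu_s)$ in $s$ and $p$ are $-v$ and $\eta$. Both are $K$-invariant, so by Lemma \ref{polygon} each takes a single value on the set of maximum points. The usual rule for differentiating a maximum now gives the two formulas.
\end{proof}

\section{Integral estimates for the Ricci potential}\label{ding}

The two normalizations (\ref{nu}) and (\ref{bary}) give an entropy inequality.

\begin{lemma}\label{jensen}
We have $I_s:=\int_{\Pi_s}e^{-\delta}d\gamma\leq1$. The image of $\nu_s$ on $\Pi_s$ is $I_s^{-1}e^{-\delta}\gamma$.
\end{lemma}

\begin{proof}
The second assertion follows from (\ref{nu}) and Lemma \ref{polygon}. By (\ref{nu}) and (\ref{bary}), $\int\delta\,d\nu_s=0$. Jensen's inequality gives
$$1\leq\int e^{\delta}\,d\nu_s=I_s^{-1}\gamma(\Pi_s)\leq I_s^{-1}.\qedhere$$
\end{proof}

Put $P_s=P\cap\{p<s^2\}\subset Q_s$. Let $\alpha_s$ be a supporting affine function of $\psi(\cdot,s)$ at the barycenter $\bar\lambda$, and define
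$$E(s)=\int_{P_s}\psi\,d\gamma,\qquad J(s)=\int_{P_s}(\psi-\alpha_s)\,d\gamma\geq0 .$$
The function $E$ plays the role of the modified Ding functional. The tail of $\gamma$ beyond $p=s^2$ decays faster than any exponential of $s$. On the other hand, $\psi$ and the coefficients of $\alpha_s$ are $O(e^s)$. Hence all errors caused by the truncation are $O(e^{-s})$. In particular,
\begin{equation}\label{EJ}
E(s)=\psi(\bar\lambda,s)+J(s)+O(e^{-s}).
\end{equation}

\begin{proposition}\label{key}
For large $s_0$,
\begin{equation}\label{int}
\int_{s_0}^\infty\int_{P_s}\big(\delta+e^{-\delta}-1\big)\,d\gamma\,ds<\infty .
\end{equation}
Moreover, for $s\geq s_0$ and every interval $I\subset\R$,
\begin{equation}\label{compact}
J(s)\leq C,\qquad \nu_s(\{\eta\in I\})\leq C|I| .
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\bf Monotonicity.} By Lemma \ref{legendre}, $E$ is locally Lipschitz. Since $\int_P(z+p-3)\,d\gamma=0$,
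$$E'(s)=-\int_{P_s}v\,d\gamma+O(e^{-s})=-\int_{P_s}\delta\,d\gamma+O(e^{-s}).$$
Lemma \ref{jensen} gives $\int_{P_s}(e^{-\delta}-1)\,d\gamma\leq\gamma(P\setminus P_s)$. Therefore
\begin{equation}\label{mono}
E'(s)\leq-\int_{P_s}\big(\delta+e^{-\delta}-1\big)\,d\gamma+Ce^{-s}.
\end{equation}
The integrand is nonnegative, so $E\leq C$.

\medskip

\noindent{\bf Lower bound.} By Lemma \ref{sections}(2), $\nu_s\leq Ce^{\psi(\lambda,s)}\|\sigma_\lambda\|^{-2}$ for all $\lambda\in Q_s$. Take $\lambda=\lambda_\epsilon:=\bar\lambda+(0,\epsilon)$ with $|\epsilon|$ small. Since $3-\beta>2$, Lemma \ref{sections}(3) gives
\begin{equation}\label{push}
\eta_*\nu_s\leq C\,e^{\psi(\lambda_\epsilon,s)-\epsilon\eta}\,d\eta .
\end{equation}
Let $\epsilon>0$, and write $\psi_\pm=\psi(\lambda_{\pm\epsilon},s)$. Using (\ref{push}) for both signs, we get
$$1\leq C\int_\R\min\big(e^{\psi_+-\epsilon\eta},e^{\psi_-+\epsilon\eta}\big)\,d\eta=\frac{2C}{\epsilon}\,e^{(\psi_++\psi_-)/2}.$$

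The function $\psi-\alpha_s$ is convex and nonnegative. By the mean value inequality, it is at most $CJ$ on a fixed ball about $\bar\lambda$. It vanishes at $\bar\lambda$, so it is at most $C_0\epsilon J$ at $\lambda_{\pm\epsilon}$, with $C_0$ independent of $\epsilon$. Fix $\epsilon$ with $C_0\epsilon\leq1/2$. Then
$$-C\leq\tfrac12(\psi_++\psi_-)\leq\psi(\bar\lambda,s)+\tfrac12J(s).$$
By (\ref{EJ}), it follows that $E\geq\frac12J-C$.

\medskip

Together with (\ref{mono}), this proves (\ref{int}) and the bound on $J$. Finally, (\ref{EJ}) gives $\psi(\bar\lambda,s)\leq C$. The second bound in (\ref{compact}) is then (\ref{push}) with $\epsilon=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have $\delta+e^{-\delta}-1\geq c\min(\delta^2,|\delta|)$. By Lemma \ref{polygon}, the image of $\tilde\omega^n$ is at most $C(N)\gamma$ on $\{f\leq N\}$. So the theorem follows from (\ref{int}).
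\end{proof}

\section{Proof of Theorem \ref{main1}}\label{angle}

By Lemmas \ref{number} and \ref{limit}, it remains to prove that
\begin{equation}\label{rv}
\lim_{\eta\to-\infty}\frac{\Psi'(\eta+r)}{\Psi'(\eta)}=e^{\beta r}\qquad\text{for all }r\in\R .
\end{equation}
Let $\eta_i\to-\infty$, and define $s_i\to\infty$ by $e^{-s_i}=\Psi'(\eta_i)$. It suffices to prove (\ref{rv}) along a subsequence of $\eta_i$.

\medskip

\noindent{\bf Step 1: the limit of $\psi$.} The functions $\psi(\cdot,s_i)-\alpha_{s_i}$ are convex and nonnegative, and they are bounded in $L^1_{loc}(P)$ by (\ref{compact}). So we may assume that they converge locally uniformly to a convex function $\psi_\infty$.

By (\ref{int}), the functions $(\lambda,\rho)\mapsto\delta(\lambda,s_i+\rho)$ tend to $0$ in $L^1_{loc}(P\times\R)$. We may assume that they also converge almost everywhere. Integrating $\partial_s\psi=-h(z+p-3)-\delta$, we find that for each $\rho\in\R$,
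$$\psi(\cdot,s_i+\rho)-\alpha_{s_i}\longrightarrow\psi_\infty-h\rho\,(z+p-3).$$
The convergence holds in $L^1_{loc}$, and hence locally uniformly by convexity.

Put $r_i=\partial_p\alpha_{s_i}$ and $\eta_\infty=\partial_p\psi_\infty$. By Lemma \ref{legendre},
\begin{equation}\label{eta}
\eta(\lambda,s_i+\rho)-r_i\longrightarrow\eta_\infty(\lambda)-h\rho
\end{equation}
at every point $\lambda$ where $\psi_\infty$ is differentiable. Call such a point \emph{good} if, in addition, $\delta(\lambda,s_i+\rho)\to0$ for almost every $\rho$. Almost every point of $P$ is good.

\medskip

\noindent{\bf Step 2: the level sets of $\eta_\infty$ have measure zero.} Choose $\rho$ such that $\delta(\cdot,s_i+\rho)\to0$ almost everywhere. By Lemma \ref{jensen}, the image of $\nu_s$ dominates $e^{-\delta}\gamma$ on $\Pi_s$. For an open interval $I$, Fatou's lemma, (\ref{eta}) and (\ref{compact}) give
$$\gamma(\{\eta_\infty-h\rho\in I\})\leq\liminf_{i\to\infty}\nu_{s_i+\rho}(\{\eta\in r_i+I\})\leq C|I| .$$

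\medskip

\noindent{\bf Step 3: the limit of $\Psi$.} Consider the convex increasing functions
$$G_i(r)=e^{s_i}\big(\Psi(r_i+r)-\Psi(r_i)\big).$$
Fix a good point $\lambda=(z,p)$. By Step 2, there are good points $\lambda'=(z',p')$ for which
$$d:=\eta_\infty(\lambda')-\eta_\infty(\lambda)\neq0$$
and $D:=h(z'+p'-z-p)$ is arbitrarily large.

Apply (\ref{typeI}) at $\lambda$ and $\lambda'$ at time $s_i+\rho$, and subtract. The term $c'(s)$ cancels. Put $r=\eta_\infty(\lambda)-h\rho$. By (\ref{eta}), for almost every $\rho$ and all large $i$,
\begin{equation}\label{incr}
\Big|\,e^{\rho}\big[G_i(r+d+o(1))-G_i(r+o(1))\big]-D\,\Big|\leq C_1 .
\end{equation}
Here $C_1$ does not depend on $\lambda'$ or $\rho$.

Take $D>C_1$. Since $G_i$ is increasing, (\ref{incr}) forces $d>0$. By convexity, (\ref{incr}) then bounds $G_i'$ on every half-line $(-\infty,r_0]$. Passing to a subsequence, $G_i\to G$ locally uniformly.

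For every $\lambda'$ as above, the limit of (\ref{incr}) holds for all $r$ by continuity:
$$D-C_1\leq e^{-\beta(r-\eta_\infty(\lambda))}\big[G(r+d)-G(r)\big]\leq D+C_1 .$$
Sum the increments at $r-d,r-2d,\dots$ We find that $G(-\infty)$ is finite, and that the function $e^{-\beta r}(G(r)-G(-\infty))$ is positive. The ratio of its supremum to its infimum is at most $(D+C_1)/(D-C_1)$. Letting $D\to\infty$, we see that it is constant. By convexity,
$$e^{s_i}\Psi'(r_i+r)=G_i'(r)\longrightarrow c\,e^{\beta r}$$
locally uniformly, for some $c>0$.

\medskip

Finally, $G_i'(\eta_i-r_i)=1$ by the choice of $s_i$. Since $G_i'$ is monotone, $\eta_i-r_i$ is bounded. Therefore
$$\frac{\Psi'(\eta_i+r)}{\Psi'(\eta_i)}=\frac{G_i'(\eta_i-r_i+r)}{G_i'(\eta_i-r_i)}\longrightarrow e^{\beta r}.$$
This proves (\ref{rv}), and with it Theorem \ref{main1}. \qed

\section{Distance estimates and Type I blow-ups}\label{dist}

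\subsection{A gradient estimate for the Hamiltonian}

The Hamiltonian of the circle action for the unnormalized flow is
\begin{equation}\label{F}
F=\tau f=\tau(3-\dv_\Omega\,\zeta)+\zeta(\theta+\varphi).
\end{equation}
It is nonnegative for $t$ near $1$, by Lemma \ref{polygon}.

\begin{lemma}\label{grad}
For $t$ near $1$ we have $|\partial F|^2=|\zeta|^2\leq C(F+\tau)$ on $X$, with norms taken with respect to $\omega(t)$. On $X_0$ we have $F\leq C\tau$.
\end{lemma}

\begin{proof}
We have $\Delta F=\dv_{\omega^n}\zeta=\dv_\Omega\,\zeta+\zeta\dot\varphi$. Together with the Bochner formula for a holomorphic vector field, this gives
\begin{equation}\label{heatF}
(\partial_t-\Delta)F=-3,\qquad(\partial_t-\Delta)|\zeta|^2=-|\nabla\zeta|^2 .
\end{equation}
Let $H=|\zeta|^2/(F+\tau)$. At a positive spatial maximum of $H$ we have $\partial|\zeta|^2=H\,\partial F$, so $|\nabla\zeta|\geq H$. At such a point,
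$$(F+\tau)(\partial_t-\Delta)H=-|\nabla\zeta|^2+4H\leq H(4-H).$$
The maximum principle bounds $H$.

Since $\zeta$ is tangent to $X_0$, it vanishes at a maximum point of $F|_{X_0}$. At that point (\ref{F}) gives $F\leq C\tau$.
\end{proof}

\subsection{Proof of Corollary \ref{cor1}}

Iterating (\ref{cone}) with $a=1/2$ gives $A(r)=r^{2\beta+o(1)}$. A density in $L^q$ would give $A(r)\leq Cr^{2(1-1/q)}$ by H\"older's inequality, which forces $q\leq(1-\beta)^{-1}$. An orbifold metric would have a rational exponent $\beta$. This proves (1).

On a local section of $\Phi$, the potentials of $\omega(t)$ converge uniformly to a potential of $\omega_T$. So (2) follows from (1).

For (3), take $x\in X_y$ and put $x_r=e^{r/2}\cdot x$. Along this curve $\eta$ increases at unit speed, and the derivative of an $S^1$-invariant function is its derivative along $\zeta$. Thus
$$\frac{d}{dr}F(x_r)=|\zeta|^2\geq0,\qquad\frac{d}{dr}(\theta+\varphi)(x_r)=F(x_r)+O(\tau).$$
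Integrate the second identity over $[-1,0]$ and over $[0,1]$. With $\eta=\log|y|^2$, this gives
$$\Psi'(\eta-1)\leq\liminf_{t\to1}F(x,t)\leq\limsup_{t\to1}F(x,t)\leq\Psi'(\eta+1).$$
By Lemma \ref{grad}, $\sqrt{F+\tau}$ is uniformly Lipschitz and tends to $0$ on $X_0$. Theorem \ref{js}(2) now gives $d_T(0,y)^2\geq c\,\Psi'(\eta-1)$.

Conversely, the curve $x_r$ with $-1\leq r\leq0$ has length at most $C\sqrt{F(x,t)}$, by the Cauchy-Schwarz inequality. So $d_T(e^{-1/2}y,y)^2\leq C\Psi'(\eta+1)$. Since $d_T$ induces the topology of $\CP^1$,
$$d_T(0,y)\leq C\sum_{j\geq0}\Psi'(\eta+1-j)^{1/2}.$$
By (\ref{rv}), both bounds for $d_T(0,y)$ are comparable to $\Psi'(\eta)^{1/2}$ when $y$ is small. \qed

\subsection{Proof of Theorem \ref{nosplit}}

Let $\cZ$ be such a limit, with regular part $\cR$ as in Theorem \ref{js}(3). By Lemma \ref{grad}, $f$ and $|\zeta|_{\tilde\omega}$ are bounded on balls of fixed radius about $x$. After passing to a subsequence, the circle actions therefore converge to an isometric action of $\R/2\pi\mathbb Z$ on $\cZ$.

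The rescaled flows have bounded geometry on a small space-time neighbourhood of any point of $\cR$. There the holomorphic field $\zeta$ is bounded with all its derivatives, and so is $f$ by (\ref{heatF}). We may assume that both converge smoothly. By Theorem \ref{main2}, $\delta\to0$ in $L^1$ on this neighbourhood. Passing to the limit in (\ref{ricpot}), we obtain
$$\ric(\omega_\infty)+\beta^{-1}\ddbar f_\infty=\omega_\infty\qquad\text{on }\cR .$$
Let $\xi$ be the Killing field on $\cR$ which generates the circle action, and let $J_\infty$ be the complex structure. Regard $\ric$ as an endomorphism by means of $\omega_\infty$. The last identity then reads
\begin{equation}\label{killing}
\nabla\xi=\beta\,J_\infty\circ({\rm Id}-\ric).
\end{equation}

Let $\mathcal A$ be the space of Lipschitz functions on $\cZ$ which are affine along all minimizing geodesics, modulo constants. The gradient $W$ of such a function is parallel on $\cR$. Since $\cR$ is connected and dense, $\mathcal A$ is finite dimensional, and the circle acts on it. A parallel field satisfies $\ric(W)=0$. So by (\ref{killing}), the generator of this action sends $W$ to
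$$[\xi,W]=-\nabla_W\xi=-\beta J_\infty W .$$
The square of the generator is thus $-\beta^2$.

If $\cZ$ split off a line, then $\mathcal A\neq0$, and $\beta$ would be a weight of a representation of the circle. This is impossible, since $0<\beta<1$. \qed

\section{Further discussions}\label{further}

Theorem \ref{main1} shows that the singular set of $\omega_T$ is not determined by the singularities of the fibres. Two questions remain.

\begin{question}
Does (\ref{cone}) hold for all initial metrics in the classes of Theorem \ref{main1}, without symmetry?
\end{question}

A positive answer is suggested by the conjecture that tangent flows depend only on the germ of the contraction \cite{SZ,JS4}.

\begin{question}
For an arbitrary Fano fibration, is $\omega_T$ smooth outside a proper analytic subset of $Y$ which depends only on $\Phi$?
\end{question}

By Theorem \ref{main1}, such a subset must in general contain regular values of $\Phi$.

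\begin{thebibliography}{99}

\bibitem{Bed} Bednarek, A. {\em Fano fibrations and twisted K\"ahler-Einstein metrics II: the K\"ahler-Ricci flow}, arXiv:2512.21910

\bibitem{BB} Berman, R. and Berndtsson, B. {\em Real Monge-Amp\`ere equations and K\"ahler-Ricci solitons on toric log Fano varieties}, Ann. Fac. Sci. Toulouse Math. (6) 22 (2013), 649--711

\bibitem{CCHZ} Cifarelli, C., Conlon, R., Hallgren, M. and Zhang, J. {\em Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733

\bibitem{Del} Delcroix, T. {\em K-stability of Fano spherical varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 53 (2020), 615--662

\bibitem{DS} Dervan, R. and Sz\'ekelyhidi, G. {\em The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020), 187--203

\bibitem{DH} Duistermaat, J.J. and Heckman, G.J. {\em On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. 69 (1982), 259--268

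\bibitem{FZ} Fu, X. and Zhang, S. {\em The K\"ahler-Ricci flow on Fano bundles}, Math. Z. 286 (2017), 1605--1626

\bibitem{He} He, W. {\em K\"ahler-Ricci soliton and $H$-functional}, Asian J. Math. 20 (2016), 645--663

\bibitem{JS1} Jian, W. and Song, J. {\em Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles}, arXiv:2609.02878

\bibitem{JS2} Jian, W. and Song, J. {\em Finite-time singularities of the K\"ahler-Ricci flow on Fano bundles II}, arXiv:2609.20513

\bibitem{JS3} Jian, W. and Song, J. {\em Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620

\bibitem{JS4} Jian, W. and Song, J. {\em Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941

\bibitem{JST} Jian, W., Song, J. and Tian, G. {\em Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945

\bibitem{Kir} Kirwan, F. {\em Convexity properties of the moment mapping, III}, Invent. Math. 77 (1984), 547--552

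\bibitem{LMTW} Lerman, E., Meinrenken, E., Tolman, S. and Woodward, C. {\em Nonabelian convexity by symplectic cuts}, Topology 37 (1998), 245--259

\bibitem{QL} Li, Q. {\em Fano deformation rigidity of rational homogeneous spaces of submaximal Picard numbers}, arXiv:1812.04173

\bibitem{LL} Li, Y. and Li, Z. {\em Equivariant $\R$-test configurations of polarized spherical varieties}, arXiv:2206.04880

\bibitem{LTZ} Li, Y., Tian, G. and Zhu, X. {\em Singular limits of K\"ahler-Ricci flow on Fano $G$-manifolds}, arXiv:1807.09167

\bibitem{PP} Pasquier, B. and Perrin, N. {\em Local rigidity of quasi-regular varieties}, Math. Z. 265 (2010), 589--600

\bibitem{PV} Pasquier, B. and Villeneuve, L. {\em Local rigidity of projective smooth horospherical varieties of Picard number two}, arXiv:2512.10694

\bibitem{SSW} Song, J., Sz\'ekelyhidi, G. and Weinkove, B. {\em The K\"ahler-Ricci flow on projective bundles}, Int. Math. Res. Not. IMRN 2013, no. 2, 243--257

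\bibitem{ST} Song, J. and Tian, G. {\em The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017), 519--595

\bibitem{SZ} Sun, S. and Zhang, J. {\em K\"ahler-Ricci shrinkers and Fano fibrations}, arXiv:2410.09661

\bibitem{TZZZ} Tian, G., Zhang, S., Zhang, Z.L. and Zhu, X. {\em Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold}, Trans. Amer. Math. Soc. 365 (2013), 6669--6695

\bibitem{Tos} Tosatti, V. {\em KAWA lecture notes on the K\"ahler-Ricci flow}, Ann. Fac. Sci. Toulouse Math. (6) 27 (2018), 285--376

\bibitem{WZ} Wang, F. and Zhu, X. {\em K\"ahler-Ricci flow on $\mathbf G$-spherical Fano manifolds}, arXiv:2305.05366

\bibitem{WW} Weber, A. and Wi\'sniewski, J.A. {\em On rigidity of flag manifolds}, Int. Math. Res. Not. IMRN 2018, no. 9, 2967--2979

\bibitem{WN} Witt Nystr\"om, D. {\em Transforming metrics on a line bundle to the Okounkov body}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 47 (2014), 1111--1161

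\end{thebibliography}

\end{document}
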